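\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ep}{\hfill$\Box$\medskip}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{cond}{Condition}
\newtheorem{asmp}{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}

\title[Chaos and strong solutions]{Chaos and absence of strong solutions in stochastic equations with rank-based coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rank-based coefficients, strong solutions, multiple collisions, Lyapunov exponents, Cauchy distribution.}
\subjclass[2020]{60H10, 60J60, 37H15}

\begin{abstract}
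Brownian particles whose drifts and volatilities are assigned by rank are known to be functions of their driving noise until three of them meet. We show that collisions of \emph{two} particles already make such a system chaotic, once it has four particles, however small the differences between neighbouring volatilities. For an explicit class of volatilities, which contains almost every choice of variances within a factor of two of each other, we deduce that there is no strong solution after a collision of sufficiently many particles. In this class, the conjecture of Ichiba, Karatzas and Shkolnikov therefore holds for collisions of high order. For stable systems with distinct neighbouring volatilities that satisfy the concavity condition of those authors, we prove that the stationary solution is strong if and only if there are at most three particles.
\end{abstract}

\maketitle

\section{Introduction}

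We consider $n\ge2$ particles on the line that move according to
\begin{equation}\label{sde}
\dd X_i(t)=\delta_{r_i(X(t))}\,\dd t+\sigma_{r_i(X(t))}\,\dd W_i(t),\qquad i=1,\dots,n .
\end{equation}
Here $r_i(x)$ is the rank of $x_i$ among the coordinates of $x$, counted from below, with ties broken by index. The $\delta_k$ are real numbers, the $\sigma_k$ are positive, and $W$ is a standard Brownian motion in $\rr^n$.

From every initial point, \eqref{sde} has a weak solution, unique in law \cite{BP}. \textsc{Ichiba, Karatzas \& Shkolnikov} \cite{IKS} proved that it is strong until the first triple collision, and conjectured that it does not remain strong afterwards. The underlying question is when the noise determines the particles.

We approach this question through the difference of two nearby solutions with the same noise. When two particles with different volatilities collide, the corresponding coordinates $p,p'$ of the difference are both replaced by
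\begin{equation}\label{cauchy}
\frac{p+p'}2+\xi\,\frac{p'-p}2\,,\qquad \xi\ \text{a standard Cauchy variable}.
\end{equation}
This rule does not involve the size of the volatilities. Its iterates contract for $n\le3$, and we shall prove that they expand for $n\ge4$.

To state the results, write $|v|=\max_iv_i-\min_iv_i$ for $v\in\rr^n$. A \emph{block} is a set $J$ of consecutive ranks. We denote by $A_J$ the restriction of the quadratic form $\sum_{k\in J}\sigma_k^2y_k^2$ to the Euclidean space $\{\sum_{k\in J}y_k=0\}$.

\begin{cond}\label{c1}
{\it (i) $\sigma_k\ne\sigma_{k+1}$ for $1\le k<n$;

(ii) $\sigma_{k-1}^2+\sigma_{k+1}^2\le4\sigma_k^2$ for $1<k<n$;

(iii) $\operatorname{tr}A_J>2\lambda_{\max}(A_J)$ for every block $J$ of at least four ranks.}
\end{cond}

\begin{cond}\label{c2}
{\it Neighbouring volatilities are distinct, and the sequence $(0,\sigma_1^2,\dots,\sigma_n^2,0)$ is concave.}
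\end{cond}

The eigenvalues of $A_J$ lie between the smallest and the largest variance in $J$. Hence (ii) and (iii) hold whenever $\max\sigma_k^2<2\min\sigma_k^2$. For the same reason, Condition \ref{c1} holds for large $n$ when $\sigma_k=\varsigma(k/n)$ with $\varsigma$ continuous, positive and strictly monotone on $[0,1]$.

The concavity in Condition \ref{c2} is the hypothesis under which \cite{IKS} excludes triple collisions and obtains strong solutions for all time from distinct initial positions. Condition \ref{c2} implies Condition \ref{c1}. Indeed, it is inherited by blocks, and (iii) is the inequality $M_0>2M_1$ proved in \cite[Section 3, Step D]{IKS}.

Two of our theorems use the customary stability assumption.

\begin{asmp}\label{stab}
{\it We have $\frac1k\sum_{j\le k}\delta_j>\frac1n\sum_{j\le n}\delta_j$ for $1\le k<n$.}
\end{asmp}

Under this assumption the centred process $\overline X=X-\frac1n\sum_iX_i$ has a unique invariant law \cite{IPBKF}. There is thus a \emph{stationary solution} $(\overline X(t),W(t))_{t\in\rr}$, unique in law. We call it \emph{strong} if $\overline X(0)$ is a function of the increments of $W$.

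We prove the following three theorems.

\begin{thm}\label{T1}
For every $\Sigma>1$ there is an integer $n_0$ with the following property. Suppose that Condition \ref{c1} holds, that $\max\sigma_k\le\Sigma\min\sigma_k$, and that at least $n_0$ coordinates of the initial point coincide. Then, whatever the drifts, \eqref{sde} has no strong solution on any interval $[0,t]$, $t>0$, and pathwise uniqueness fails.
\end{thm}

\begin{thm}\label{T2}
Let Assumption \ref{stab} hold. Under Condition \ref{c1}, the stationary solution is not strong if $n\ge4$.

Under Condition \ref{c2}, it is strong if and only if $n\le3$. For $n\ge4$, the conditional law of $\overline X(0)$ given $W$ then has almost surely no atoms.
\end{thm}

\begin{thm}\label{T3}
Let Assumption \ref{stab} and Condition \ref{c2} hold. Let $X,X'$ be the strong solutions started from points $x,x'$, each with distinct coordinates, where $|x'-x|>0$. Put $D=X'-X$. If $n\le3$, then $|D(t)|\to0$ almost surely. If $n\ge4$, then
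\begin{gather}
\liminf_{T\to\infty}\ \frac1T\ \liminf_{x'\to x}\ \E\log\frac{|D(T)|}{|D(0)|}>0,\label{lyap}\\
\lim_{\eta\downarrow0}\ \limsup_{t\to\infty}\ \pp\big(|D(t)|<\eta\big)=0.\label{nosync}
\end{gather}
\end{thm}

\begin{rmk}
By Theorem \ref{T1} there is an absolute constant $n_0$ such that, for $n\ge n_0$ and almost every $(\sigma_1^2,\dots,\sigma_n^2)\in[1,2]^n$, the system has no strong solution from the origin. When all the volatilities are equal, it has one from every point \cite{Ve}.

Theorem \ref{T1} applies in particular under Condition \ref{c2}, where no triple collision takes place at any positive time. In the stationary solution of Theorem \ref{T2} under that condition, none takes place at all. In the financial reading of \eqref{sde} \cite{BFK}, the whole history of shocks determines the market weights of three stocks, but not those of four.

The collision in Theorem \ref{T1} is placed at time zero, because Condition \ref{c1} excludes later collisions of four or more particles. We do not determine the least $n_0$, and we make no claim about the conjecture of \cite{IKS} for a collision of exactly three particles. \hfill$\Box$
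\end{rmk}

The two-particle system was solved by \textsc{Fernholz, Ichiba, Karatzas \& Prokaj} \cite{FIKP}. \textsc{Sarantsev} \cite{Sa} showed that concavity of $(\sigma_k^2)$ is necessary and sufficient for the absence of triple collisions; collisions of higher order are studied in \cite{BS,IS}. The closest earlier result is due to \textsc{Ichiba \& Karatzas} \cite{IK2}, who treat three particles with a vanishing volatility and find a loss of strength at the triple collision. \textsc{Bass \& Burdzy} \cite{BB} prove pathwise non-uniqueness for a reflected Brownian motion in a quadrant, also by following the difference of two solutions from one face to the next. The classical example of randomness that enters from the infinitely remote past is that of \textsc{Tsirelson} \cite{Ts}.

Several ideas are borrowed. Lemma \ref{pair} is in the spirit of \textsc{Le Gall} \cite{LG} and of the coalescence theorem in \cite{BBKM}. Bounding Lyapunov exponents by subharmonicity goes back to \textsc{Herman} \cite{He}. For smooth random flows, the passage from a positive exponent to the absence of synchronization and of atoms is due to \textsc{Baxendale \& Stroock} \cite{BaS} and \textsc{Ledrappier \& Young} \cite{LY}. Their results do not apply here, since the coefficients are discontinuous and differences of coordinates do coalesce.

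\medskip
\noindent{\it Preview:} Section \ref{s2} gathers facts about a single solution. Section \ref{s3} derives the rule \eqref{cauchy} for groups of two or three particles. Section \ref{s4} shows that products of the corresponding matrices expand when $n\ge4$. Section \ref{s5} transfers this expansion to \eqref{sde} and proves the theorems.

\section{Preliminaries}\label{s2}

Let $Y_1\le\dots\le Y_n$ be the ranked particles and $Z_k=Y_{k+1}-Y_k$ the gaps. We say that \emph{bond $k$ fires} when $Z_k=0$. We shall use the following known results.

\begin{prop}\label{known}
(a) {\rm\cite[Section 2]{IKS}, \cite{Ta}.} There are independent Brownian motions $\beta_k$, and continuous nondecreasing processes $\Lambda_k$ that grow only when $Z_k=0$, such that, with $\Lambda_0=\Lambda_n=0$,
\[
\dd Y_k=\delta_k\,\dd t+\sigma_k\,\dd\beta_k+\tfrac12(\dd\Lambda_{k-1}-\dd\Lambda_k).
\]
Thus $Y$ is normally reflected in a convex cone, and is a function of $Y(0)$ and $\beta$.

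(b) {\rm\cite[Section 7]{HW}, \cite{IPBKF}.} For $t>0$ the law of $Z(t)$ is equivalent to Lebesgue measure on the orthant. Under Assumption \ref{stab}, $Z$ is ergodic and converges in total variation from every initial point.

(c) {\rm\cite{FIKP,IKS,VW}.} For $n=2$, pathwise uniqueness holds from every point. For $n=3$ and $|X(0)|>0$, it holds until the first triple collision. Such a collision has positive probability if and only if $2\sigma_2^2<\sigma_1^2+\sigma_3^2$.

(d) {\rm\cite{Ch}.} Strong existence and uniqueness in law together imply pathwise uniqueness.
\end{prop}

Suppose that the particles are split into groups occupying blocks of ranks. In the \emph{decoupled system}, each group solves \eqref{sde} on its own, with the coefficients of its block. A solution of \eqref{sde} solves the decoupled system until two groups touch, and can be continued as a solution of it. By \cite{BP}, the decoupled groups, together with their Brownian motions, are independent.

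The process $\theta^{-1}X(\theta^2\,\cdot)$ solves \eqref{sde} with drifts $\theta\delta$. Constants $c,C$ may depend on $n,\sigma,\delta$, unless they are called absolute, but they are uniform over the drifts $\theta\delta$, $0<\theta\le1$. By Girsanov's theorem, the laws for different $\theta\in[0,1]$ are equivalent on bounded time intervals, with densities bounded in $L^2$. They depend continuously on $\theta$ in total variation, uniformly in the initial point.

We treat two settings in parallel.
\begin{itemize}
\item[(S)] Assumption \ref{stab} holds, and $\pp_\pi$ is the law of the stationary gap process.
\item[(O)] $X(0)=0$, and $\pp_\pi$ is the law of $Z(1+\cdot)$ for the \emph{driftless} system.
\end{itemize}
In both, $\pi$ is the initial law under $\pp_\pi$. For the driftless system in (O), the process $e^{-s/2}Z(e^s)$, $s\in\rr$, is stationary and ergodic, because $Z$ is a function of $\beta$ that commutes with scaling.

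For $n\ge4$, put $q=1\wedge\min_k(Z_k+Z_{k+1}+Z_{k+2})$. We divide time into consecutive \emph{cells}. A cell that begins with $q=q_0$ ends when some gap has changed by $q_0/30$, or after time $q_0^2$, whichever comes first. During the cell, $0.9q_0\le q\le1.1q_0$. The gaps that are initially at least $q_0/3$ stay above $0.3q_0$, and they split the particles into two or more groups of size at most three. Given a horizon $T$, let
\[
\nu=\log(1/q(0))+\#\{\text{cells that begin in }[0,T]\}.
\]

\begin{lemma}\label{cells}
Under Condition \ref{c1}, $\nu$ is integrable, both under $\pp_\pi$ and from every point with distinct coordinates. In particular, four particles never collide at a positive time.
\end{lemma}

\noindent{\bf Proof.} Let $J$ be a block of at least four ranks, let $y$ be the vector $(Y_k)_{k\in J}$ minus its mean, and put $s_J=(\sum y_k^2+\eta^2)^{1/2}$, where $0<\eta\le1$. Apply It\^o's formula to
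\[
\log s_J+\gamma s_J^{-1}\textstyle\sum_{k\in J}ky_k .
\]
The second-order term of $\log s_J$ is at least $(\operatorname{tr}A_J-2\lambda_{\max}(A_J))/(2s_J^2)$. So for small $\gamma>0$ the $\dd t$ terms add up to at least $cs_J^{-2}-C$. If $k,k+1\in J$, then $\Lambda_k$ does not move $s_J$ and contributes $\gamma\,\dd\Lambda_k/(2s_J)$. If only one of $k,k+1$ lies in $J$, then $\Lambda_k$ contributes at least $-C\,\dd\Lambda_k/s_J$, and on its support $s_{J\cup\{k,k+1\}}\le Cs_J$.

The mean of $\log s_J(t)-\log s_J(0)$ is bounded above uniformly in $\eta$. This is clear for a fixed initial point, and follows from stationarity or scaling under $\pp_\pi$. Downward induction on the size of $J$ now bounds
\[
\E\int_0^ts_J^{-2}\,\dd u+\sum_{k,k+1\in J}\E\int_0^ts_J^{-1}\,\dd\Lambda_k
\]
uniformly in $\eta$. Hence $\E\int_0^tq^{-2}\dd u<\infty$. Under $\pp_\pi$ this also gives $\E\,q(0)^{-2}<\infty$. Finally, each cell lasts at least $cq_0^2$ with conditional probability at least $c$. The expected number of cells is therefore at most $C\,\E\int_0^{T+1}q^{-2}\dd u$. \ep

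For $n=3$ and $|X(0)|>0$, let $T_1$ be the first collision time. Let $T_{j+1}$ be the first time after $T_j$ at which the bond other than the one at $T_j$ fires. The times $T_j$ increase to the triple collision time, which may be infinite.

\begin{lemma}\label{radial}
Let $n=3$ and let Condition \ref{c1} hold. There is $b\in(0,\frac12\log2)$ such that
\[
H=\sup\big\{\log(|X(0)|/|X(t)|)-bj:\ j\ge1,\ t\le T_j\wedge1\big\}
\]
satisfies $\pp(H>u)\le Ce^{-cu}$, uniformly in $X(0)$.
\end{lemma}

\noindent{\bf Proof.} By Girsanov's theorem and the Cauchy--Schwarz inequality, we may assume that $\delta=0$. Put $\Delta^2=\sigma_1^2\sigma_2^2+\sigma_2^2\sigma_3^2+\sigma_1^2\sigma_3^2$. A linear map turns $Z$ into a standard reflected Brownian motion in a wedge of angle $\omega=\arctan(\Delta/\sigma_2^2)$. On the two faces, the push towards the vertex per unit of normal push is
\[
\tau_1=\frac{\sigma_1^2-\sigma_2^2}{2\Delta}\qquad\text{and}\qquad\tau_2=\frac{\sigma_3^2-\sigma_2^2}{2\Delta}.
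\]
After the usual time change, the polar angle is a reflected Brownian motion in $[0,\omega]$, with regulators $K_1,K_2$. The logarithm of the radius is an independent Brownian motion minus $\tau_1K_1+\tau_2K_2$.

The successive crossings of $[0,\omega]$ are independent. Their durations and regulator increments have exponential moments, and each regulator increment has mean $\omega$. By Chernoff's bound, any positive $b>\omega(\tau_1+\tau_2)/2$ therefore has the stated tail property. It remains to check that $\omega(\tau_1+\tau_2)<\log2$. If $\tau_1+\tau_2>0$, then $y=\Delta/\sigma_2^2>\sqrt2$, and (ii) gives
\[
\omega(\tau_1+\tau_2)=\frac{\sigma_1^2+\sigma_3^2-2\sigma_2^2}{2\sigma_2^2}\cdot\frac{\arctan y}y\le\frac{\arctan\sqrt2}{\sqrt2}<0.68<\log2.
\]
\ep

\begin{lemma}\label{rounds}
Fix $\tau>0$ and $\Sigma>1$. For all large $n$, and all volatilities with $\max\sigma_k\le\Sigma\min\sigma_k$, the following holds for the driftless system started at the origin. With probability at least $1/2$, every bond fires during $[1,e^\tau]$.
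\end{lemma}

\noindent{\bf Proof.} In this proof, constants depend only on $\tau$ and $\Sigma$. Normalize $\min\sigma_k=1$ and let $k\le n/2$. We have
\[
\Lambda_k(t)=2\sum_{j\le k}\big(\sigma_j\beta_j(t)-Y_j(t)\big).
\]
The sum of the $k$ lowest coordinates is a concave function, and $X$ is a martingale whose diffusion matrix dominates the identity. So $\E\Lambda_k(1)$ is at least its value for independent standard Brownian motions. Dividing these into $k$ groups of size $\lfloor n/k\rfloor$ gives $\E\Lambda_k(1)\ge ck\sqrt{\log(n/k)}$. By scaling, $\E\Lambda_k(t)=\sqrt t\,\E\Lambda_k(1)$.

Normal reflection in a convex set does not increase Euclidean distances. Hence $\Lambda_k(t)$ is a Lipschitz function of $\beta$ for the Cameron--Martin norm, with constant $4\Sigma\sqrt{kt}$. Gaussian concentration yields
\[
\pp\big(\Lambda_k(e^\tau)=\Lambda_k(1)\big)\le4(k/n)^{ck}.
\]
The sum over $k\le n/2$ tends to zero by dominated convergence. The other bonds are treated symmetrically. \ep

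The last lemma of this section allows us to assume the following property, without deciding whether it holds.
\begin{itemize}
\item[(U)] For every block $\{k-1,k,k+1\}$, either $2\sigma_k^2\ge\sigma_{k-1}^2+\sigma_{k+1}^2$, or the three-particle system of that block has a strong solution from the origin.
\end{itemize}
Condition \ref{c2} implies (U). By scaling, (U) carries over to the drifts $\theta\delta$, $\theta>0$. Under Condition \ref{c1} and (U), pathwise uniqueness holds for \eqref{sde} from every point with distinct coordinates. To see this, apply Proposition \ref{known}(c),(d) to the groups of each cell.

\begin{lemma}\label{U}
If (U) fails, then for no solution and no $s<t$ is $X|_{[s,t]}$ a function of $X(s)$ and $W$.
\end{lemma}

\noindent{\bf Proof.} Take a block that violates (U), and let $h>0$. Start its three-particle system at the origin, and stop it at time $h$ or on leaving $[-h,h]^3$. The stopped path is not a function of its noise. Otherwise, using this fact after each triple collision and Proposition \ref{known}(c) in between, we would obtain pathwise uniqueness for all time.

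Let $h$ be small. By Proposition \ref{known}(b),(c), with positive probability there is a stopping time in $(s,t-h)$ at which the particles of this block collide, while all others are at distance at least $2h$. Decouple the block at that time. With positive conditional probability the other particles move by less than $h$ during the next $h$ units of time. The block and its noise are independent of the other particles and their noise. So if $X|_{[s,t]}$ were a function of $X(s)$ and $W$, conditioning on the past and on the other particles would exhibit the stopped path as a function of its own noise. \ep

\section{Collisions in small groups}\label{s3}

From now on Condition \ref{c1} and (U) are in force, except where stated otherwise. We denote by $X,X'$ two solutions with the same noise, and put $D=X'-X$. By pathwise uniqueness and translation invariance, $D$ is constant once $|D|=0$. It is also constant while the two configurations are in the same order, and in particular while all gaps of $X$ exceed $|D|$.

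In this section $n\in\{2,3\}$. Initial points with three equal coordinates are allowed only if triple collisions can occur. We enlarge the probability space by independent variables when needed.

\begin{lemma}\label{pair}
Let $n=2$ and $|X(0)|,|D(0)|\le\ve\le1$. There is a planar Brownian motion $B$, started at $D(0)$, such that the following holds with probability at least $1-C\ve^{1/6}$. The particles of $X$ collide before time $\ve$. Moreover, $D$ traces the path of $B$ up to its first visit to the diagonal, and arrives there by time $\ve$.
\end{lemma}

\noindent{\bf Proof.} The collision fails to occur with probability at most $C\sqrt\ve$. Put $d=D_1-D_2$ and $U=X_1'-X_2'$. We may assume that $d(0)>0$. Let $\zeta$ be the first zero of $d$. Up to a null set of times, the two orders differ exactly on $A=\{t:0<U<d\}$. With $\kappa=|\sigma_1-\sigma_2|>0$,
\[
\dd D_i=\mathbf 1_A\big(\pm\kappa\,\dd W_i+O(1)\,\dd t\big),\qquad i=1,2.
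\]
Remove these drifts on $[0,\ve]$ by Girsanov's theorem. This changes the law by at most $C\sqrt\ve$ in total variation, so it suffices to work under the new law. There $D(t)=B(\kappa^2\int_0^t\mathbf 1_A\,\dd u)$ for a planar Brownian motion $B$.

Let $\zeta_B$ be the time at which $B$ hits the diagonal, and let $I=\int_0^{\zeta_B}\dd u/(B_1-B_2)$. The process $B_1-B_2$ reaches $\ve^{3/4}$ before zero with probability at most $\ve^{1/4}$. The integral, stopped at that level, has mean at most $C\ve\log(e/\ve)$, by the formula for the Green function of an interval. Thus, with probability at least $1-C\ve^{1/4}$,
\begin{equation}\label{goodB}
I\le\ve^{2/3}\qquad\text{and}\qquad\zeta_B\le\kappa^2\ve/2 .
\end{equation}

Choose a $C^2$ function $\phi\ge0$ with $\phi(y)=|y-\frac12|$ outside $(0,1)$. The function $(U,d)\mapsto d\,\phi(U/d)$ has bounded gradient. Its Hessian is $O(1/d)$ and vanishes outside $\{0<U<d\}$. By It\^o's formula, for $t<\zeta\wedge\ve$,
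\[
0\le d(t)\,\phi\big(U(t)/d(t)\big)\le C\ve+M(t)+CI,
\]
where $M$ is a martingale with $\dd\langle M\rangle=(\sigma_1^2+\sigma_2^2)\,\dd t$ off $A$. If \eqref{goodB} holds and $\zeta>\ve$, then $\langle M\rangle(\ve)\ge c\ve$, while $\min_{[0,\ve]}M\ge-C\ve^{2/3}$. This has probability at most $C\ve^{1/6}$. \ep

At the diagonal, the common value of $B_1$ and $B_2$ has the law \eqref{cauchy}. We now iterate Lemma \ref{pair}.

An \emph{ideal motion} is a path in $\rr^n$ made of consecutive pieces. In each piece two coordinates, chosen on the basis of the past, follow a fresh planar Brownian motion until they agree. For $n=2$ there is one piece. For $n=3$ there are infinitely many, and each pair contains the name that was left out of the preceding pair.

For $n=3$, every piece after the first multiplies $|\cdot|$ by an independent copy of $|1+\xi|/2$, and
\[
\E\log\big(|1+\xi|/2\big)=-\tfrac12\log2 .
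\]
Fix $b'\in(b,\frac12\log2)$. Start an ideal motion at $v$, and let $v^j$ be its value at the beginning of the $j$th piece. Then
\begin{equation}\label{ideal}
\sup_je^{b'j}|v^j|\le\Xi\,|v|,\qquad\text{and each coordinate moves by at most }\Xi\,|v|,
\end{equation}
where $\Xi$ has a uniformly bounded moment of some small positive order.

\begin{lemma}\label{group}
Let $K\ge1$, $T\in(0,\infty]$, $0<r\le1$ and $|D(0)|\le\ve r$. For $n=3$, let $|X(0)|>0$ and
\[
G=\big\{\,|X(t)|\ge K^{-1}re^{-bj}\ \text{ for all }j\ge1,\ t\le T_j\wedge T\,\big\}.
\]
For $n=2$, let $G$ be the sure event. There is an ideal motion started at $D(0)$ with the following property on $G$, outside an event whose probability tends to zero with $\ve$, at a rate depending only on $K$.

On $[0,T]$ the process $D$ follows the ideal motion. Its $j$th piece concerns the pair that collides at $T_j$, and is traversed in a time window of length at most $K\sqrt\ve$ that contains $T_j$.

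The windows are disjoint and begin at stopping times. The Brownian motion of each piece is independent of the past when its window opens, and is known when it closes.
\end{lemma}

\noindent{\bf Proof.} Put $r_j=K^{-1}re^{-bj}$ and $\ve_j=K\sqrt\ve\,e^{-(b'-b)j}$, and let $\ve$ be small. The first window opens at the first time $S_1$ at which some gap of $X$ is at most $|D|$. Later, $S_j$ is the first time after window $j-1$ at which the other gap is at most $|D|$. Window $j$ has length $\ve_jr_j^2$.

Suppose that the first $j-1$ windows were successful and that $|D(S_j)|\le\ve_jr_j$. On $G$, the third particle is then far from the pair, since $|X(S_j)|\ge r_j$. With conditional probability at least $1-C\ve_j$, no particle of $X$ or $X'$ moves by more than $r_j/10$ during the window. The pair is then decoupled in both systems. Lemma \ref{pair}, applied at scale $r_j$, shows that the window is successful with conditional probability at least $1-C\ve_j^{1/6}$. After that, $D$ is constant until $S_{j+1}$, by pathwise uniqueness for two particles.

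If the construction fails or passes time $T$, complete the ideal motion with independent pieces, assigned to further windows of the same lengths. By \eqref{ideal}, the requirement $|D(S_j)|\le\ve_jr_j$ holds for all $j$ unless $\Xi>\ve^{-1/2}$. The total probability of failure on $G$ is thus at most
\[
\pp(\Xi>\ve^{-1/2})+C\sum_j\ve_j^{1/6}.
\]
If the $T_j$ accumulate before $T$, then $|D|=0$ at their limit, and $D$ is constant afterwards. For $n=2$, only the first window is needed. \ep

The next lemma will prevent two solutions from merging. It holds from every configuration, however close to a triple collision.

\begin{lemma}\label{keep}
There are $\ve_0,p_0,K_0>0$ with the following property. If $|D(0)|\le\ve\le\ve_0$ and $i$ is any name, then with probability at least $p_0$, during $[0,1]$, the coordinate $D_i$ moves by at most $\ve/8$, and every coordinate moves by at most $K_0\ve$.
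\end{lemma}

\noindent{\bf Proof.} We treat $n=3$; for $n=2$, the first piece in Step A suffices.

\smallskip
\noindent{\bf Step A.} Consider an ideal motion with $|v|\le a\ve$, where $a\ge1$. With probability at least $p(a,\eta)>0$, a piece moves a prescribed member of its pair by at most $\eta\ve$, and moves the other by at most $C_a\ve$.

Call $i$ marked, and mark every name once it has been paired with a marked one. In the first three pieces, prescribe $i$ if it is in the pair, and otherwise a marked member if there is one. After these pieces all names are marked, so all coordinates are within $3\eta\ve$ of $v_i$. Choose $\eta$ small and apply \eqref{ideal} to the remaining pieces. With probability at least $2p(a)>0$, coordinate $i$ never moves by more than $\ve/16$, and no coordinate moves by more than $C_a\ve$.

By Lemmas \ref{radial} and \ref{group}, there is $L(a)$ such that the same holds for $D$ on $[0,1]$, with probability at least $p(a)$, provided that
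\[
|D(0)|\le a\ve\qquad\text{and}\qquad L(a)\ve\le1\wedge|X(0)|.
\]

\noindent{\bf Step B.} It remains to treat $|X(0)|<L(1)\ve$. Rescale so that $\ve=1$, and call the other two names $j,l$. Change the measure so that $W_j$ and $W_l$ acquire drifts $m$ and $-m$ on $[0,h]$. Choose $h$ small, independently of $m$, so that with probability at least $1/2$ all the other terms in the equations for $X$ and $X'$ stay below $1/100$.

On that event $D_i$ moves by at most $1/50$. After time $C/m$, both systems are in the order $l,i,j$. So $D$ stays bounded, and $|D(h)|\le a$, with bounds that do not depend on $m$. Now take $m$ so large that $|X(h)|\ge L(a)$. The event has probability at least $c$ under the original measure, and Step A applies from time $h$ on. \ep

\section{Products of Cauchy matrices}\label{s4}

Let $n\ge4$. For $v\in\rr^n$ put $g_k(v)=v_{k+1}-v_k$, and let
\[
a_k=\tfrac12(e_{k+1}-e_k),\qquad s_k=\tfrac12(e_{k+1}+e_k).
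\]
The rule \eqref{cauchy} at bond $k$ is the linear map
\[
\Gamma_k(\xi)v=v+g_k(v)(\xi s_k-a_k).
\]
We have $\Gamma_k(\xi')\Gamma_k(\xi)=\Gamma_k(\xi)$, and $\Gamma_k$ commutes with $\Gamma_l$ if $|k-l|\ge2$.

For a word $w=k_1\dots k_m$, let $M_w=\Gamma_{k_m}(\xi_m)\cdots\Gamma_{k_1}(\xi_1)$, with independent standard Cauchy variables $\xi_j$. We also allow a word to contain finitely many infinite stretches in which two adjacent letters alternate. By \eqref{ideal}, the products along such a stretch converge, and the supremum of their norms has a moment of positive order. A \emph{round} is a word that contains every letter $1,\dots,n-1$.

\begin{prop}\label{matrix}
There is an absolute constant $c_*>0$ such that, if $w$ contains $N$ disjoint rounds, then
\[
\E\log|M_wv|\ge\log|v|+c_*N-C_n\qquad\text{whenever }|v|>0 .
\]
\end{prop}

\noindent{\bf Proof.} By the domination just noted and Fatou's lemma, it suffices to treat finite words. Constants without a subscript are absolute in this proof.

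\smallskip
\noindent{\bf Step A: a submartingale.} With indices modulo $n$, define the Euclidean seminorm
\[
\|v\|^2=\sum_{k=1}^n(v_{k+2}-v_k)^2 .
\]
Since $n\ge4$, the vectors $e_k$ and $e_{k+1}$ are orthogonal and have squared length $2$. Thus $a_k,s_k$ are orthonormal. This is the point at which four particles are needed.

Put $g=g_k(v)$, $y=\langle v,s_k\rangle$ and $z=\langle v,a_k\rangle$. Let $R$ be the distance from $v$ to the plane spanned by $e_k,e_{k+1}$, and put $\rho=(R^2+(z-g)^2)^{1/2}$. Then $\|\Gamma_k(\xi)v\|^2=(y+g\xi)^2+\rho^2$. The Poisson formula for the half-plane gives
\begin{equation}\label{gain}
\exp\big(2\,\E\log\|\Gamma_k(\xi)v\|\big)=y^2+(\rho+|g|)^2=\|v\|^2+2\big(\rho|g|-g(z-g)\big).
\end{equation}
Call $\E\log\|\Gamma_k(\xi)v\|-\log\|v\|$ the \emph{gain} of the step. It is nonnegative, and it is positive if $g(z-g)<0$. For $g>0$ we have $\rho-(z-g)\ge\sqrt{R^2+z^2}-z\ge R^2/(2\|v\|)$, and the case $g<0$ is symmetric. Hence
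\begin{equation}\label{gain2}
\text{gain}\ \ge\ \tfrac12\log\big(1+|g|R^2/\|v\|^3\big).
\end{equation}

By \eqref{gain}, after the first letter $k$ the mean of $\log\|\cdot\|$ is at least $\log\max(\|v\|,|g_k(v)|)\ge\log|v|-C_n$. Also $\|\cdot\|\le\sqrt n\,|\cdot|$. It therefore suffices to show that any four consecutive rounds produce an expected total gain of at least $c$, from any $v$ with $\|v\|>0$.

\smallskip
\noindent{\bf Step B: the case $n=4$.} Using the relations between the $\Gamma_k$, we may assume that successive letters $2$ are separated by $1$, by $3$, or by $13$. Four rounds then contain one of the patterns
\[
2\,13\,2\,k,\qquad2\,1\,2\,3\,2\,k,\qquad2\,3\,2\,1\,2\,k,\qquad k\in\{1,3\}.
\]
After the first letter of the pattern, the gradient is $(g_1,0,g_3)\ne0$. In each pattern, just before the last $2$, both $g_2$ and $g_1+g_2+g_3$ are almost surely nonzero. The letter $2$ preserves the sum and gives $g_1$ a Cauchy law. So $g_1g_3>0$ afterwards with positive probability.

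When $g_2=0$, a direct computation gives $g(z-g)=-g_1g_3$ for both $k=1$ and $k=3$. The last letter thus has positive expected gain. This expectation is a lower semicontinuous function of the direction of the initial pair $(g_1,g_3)$, so it is bounded below.

\smallskip
\noindent{\bf Step C: a maximal inequality.} Let $v^j$ be the vector after $j$ letters, and put $\gamma_j=1\wedge|g_{k_j}(v^{j-1})|$. For a stopping index $\tau$ and $0<\eta\le1$, we claim that
\begin{align}
\pp\big(\max_{j\le\tau}\|v^j-v^0\|\ge\eta\big)&\le\frac C\eta\,\E\sum_{j\le\tau}\gamma_j,\label{w1}\\
\pp\big(\max_{j\le\tau}|g_k(v^j-v^0)|\ge\eta\big)&\le\frac C\eta\,\E\sum_{j\le\tau,\ |k_j-k|\le1}\gamma_j.\label{w2}
\end{align}
Indeed, let $f(v)=1-\exp(-\|v-v^0\|^2/\eta^2)$. The term $-ga_k$ changes $f$ by at most $C\min(1,|g|/\eta)$. By symmetry, the term $\xi gs_k$ changes its mean by at most $C\,\E\min(1,\xi^2g^2/\eta^2)\le C\min(1,|g|/\eta)$. Optional stopping gives \eqref{w1}. The proof of \eqref{w2} is the same.

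\smallskip
\noindent{\bf Step D: the case $n\ge5$, first round.} Let $\|v^0\|=1$. Stop at the end of the round, or earlier if $\|v^j-v^0\|\ge1$, which we call an exit. Put $S=\E\sum_{j\le\tau}\gamma_j$. By \eqref{w1}, the probability of an exit is at most $CS$.

If there is no exit, then every $g_k$ vanishes at some moment. Apply \eqref{w2} with $\eta_k=1\wedge|g_k(v^0)|$ and sum over $k$. Since $\|v\|\le4\sum_k|g_k(v)|$, we have $\sum\eta_k\ge1/4$. So the probability of no exit is also at most $CS$. It follows that $S\ge c$.

At step $j\le\tau$, the event $|\xi_jg|\ge10(2+|g|)$, where $g=g_{k_j}(v^{j-1})$, has conditional probability at least $c\gamma_j$. It forces an exit, so these events are disjoint. On it, $\|v^j/(\xi_jg)-s_{k_j}\|\le1/10$. Thus, with probability at least $c$, the first round produces a multiple of a vector $v$ with
\begin{equation}\label{near}
\|v-s_k\|\le1/10\quad\text{and}\quad g_k(v)=0\qquad\text{for some }k.
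\end{equation}

\noindent{\bf Step E: the case $n\ge5$, second round.} Start from \eqref{near}. Stop just after the first letter $k\pm1$, or earlier if $\|v^j-s_k\|>1/5$. Until then, letters $k$ have no effect.

For $l\ne k$, the projection of $s_k$ on the plane of $e_l,e_{l+1}$ has squared length at most $5/8$. So before each effective step we have $R\ge\sqrt{3/8}-1/5$ and $\|v\|\le6/5$. By \eqref{gain2}, the step gains at least $c\gamma_j$.

While $v_k=v_{k+1}$, we have $g_{k+1}=v_{k+2}-v_k$ and $g_{k-1}=v_{k+1}-v_{k-1}$. These differ by at most $1/5$ from their values $\mp1/2$ at $s_k$. So either we reach a letter $k\pm1$, for which $\gamma_j\ge3/10$, or we leave the ball first. Together with \eqref{w1}, this gives $\E\sum_{j\le\tau}\gamma_j\ge c$. The expected gain is therefore at least $c$. \ep

\section{Absence of strong solutions}\label{s5}

The first subsection shows that two solutions cannot approach each other too fast. The second shows that they separate when they are close. The third combines these facts, and the last treats $n\le3$. In the first three, $n\ge4$.

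\subsection{Solutions do not merge}

\begin{prop}\label{nomerge}
Let $X(0),X'(0)$ each have distinct coordinates, with $|D(0)|>0$. Then
\[
\sup_{t\le T}\log^-|D(t)|\le\log^-|D(0)|+C\nu+H,
\]
where $H\ge0$ and $\pp(H>u)\le e^{-cu}$. The constants do not depend on the initial points.
\end{prop}

\noindent{\bf Proof.} Consider a stopping time, in a cell that began with $q=q_0$, at which $0<|D|=\ve\le c_0q_0$, where $c_0$ is small. There are names $i,j$ in different groups with $|D_i-D_j|\ge\ve/2$. Apply Lemma \ref{keep} to each decoupled group, using $i$ and $j$ in theirs. With conditional probability at least $p_0^n$, the decoupled systems satisfy
\[
\ve/4\le|D|\le(1+2K_0)\ve<0.3q_0
\]
for the rest of the cell. On this event the groups of $X'$ do not touch either, so the true systems coincide with the decoupled ones.

Use this at the successive times at which $|D|$ has fallen by a further factor $5$, starting from the level $\min(|D|,c_0q_0)$ at the beginning of the cell. Throughout the $l$th cell, $|D|$ stays above $e^{-H_l}$ times that level, where $H_l$ has a uniformly exponential conditional tail. From one cell to the next, $q_0$ falls by a factor of at most $0.9$. Finally, $\exp(c\sum_{l\le m}(H_l-C))$ is a supermartingale for suitable $c,C$. We let $H$ be the supremum of these sums over $m\ge0$. \ep

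\subsection{Nearby solutions separate}

Write $[y]_K=\max(-K,\min(y,K))$. Fix a subdivision of $[0,T]$ into finitely many intervals. Let $N$ be the number of those in which every bond fires.

\begin{prop}\label{expand}
Let $x$ have distinct coordinates and let $\theta_0\in\{0,1\}$. For the system with drifts $\theta\delta$, put
\[
\psi_K(x)=\liminf_{x'\to x,\ \theta\to\theta_0}\ \E\Big[\log\frac{|D(T)|}{|D(0)|}\Big]_K ,
\]
where $|x'-x|>0$ and $0<\theta\le1$. Then
\[
\psi_K(x)\ge-C\,\E_x\nu-C\qquad\text{and}\qquad\liminf_{K\to\infty}\psi_K(x)\ge c_*\,\E_xN-C_n ,
\]
where $\E_x$ refers to the drifts $\theta_0\delta$.
\end{prop}

\noindent{\bf Proof.} The first bound follows from Proposition \ref{nomerge}.

Refine the subdivision to a deterministic grid of mesh at most one. By Lemma \ref{cells}, if the mesh is small, then with probability close to one no three consecutive bonds all fire within one grid interval. On that event, the bonds that fire in an interval link the particles into groups of size at most three. A group of two gives a single letter. A group of three gives the finite or infinite alternating word of the bonds that fire at its times $T_j$. The list $w$ of all these words is the \emph{record} of the path. It takes countably many values and determines $N$. Concatenated in time order, it forms a word with $N$ disjoint rounds.

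Label the particles so that $x$ is increasing, and write $x'=x+\ve v$. Let $V(t)$ be the vector $D(t)/\ve$, with its coordinates listed according to the ranks in $X(t)$. We claim that, as $\ve\to0$ and $\theta\to\theta_0$,
\begin{equation}\label{lin}
\E\big[f(V(T));\,\text{record}=w\big]-\pp_x(\text{record}=w)\,\E f(M_wv)\longrightarrow0 .
\end{equation}
Here $f$ is bounded and uniformly continuous for $|\cdot|$, and the convergence is uniform for bounded $|v|$.

\smallskip
\noindent{\bf Step 1.} Consider one decoupled group on the first grid interval $[0,h]$. Apply Lemmas \ref{radial} and \ref{group}. The probability that $h$ lies in a window containing a collision tends to zero, since $X(h)$ has distinct coordinates. Exchanging the two names of a pair after their piece does not change $V$. So, with probability tending to one, $V(h)$ is obtained from $v$ by applying the maps $\Gamma_k(\xi_j)$ along the word of the group. The $\xi_j$ are independent Cauchy variables, read off from the pieces of the ideal motion.

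The $\xi_j$ are asymptotically independent of the ranked paths. Indeed, let $F$ be a bounded measurable function of those paths, and let $f_1,\dots,f_m$ be bounded. For the drifts $\theta_0\delta$, the martingale $\E[F\,|\,\mathcal F_t]$ is continuous, by Proposition \ref{known}(a). Changing $\theta_0$ to $\theta$ alters it by a uniform $o(1)$. In $\E[F\prod_{j\le m}f_j(\xi_j)]$, replace $F$ by its conditional expectation at the end of window $m$. Since the windows shrink, we may then replace it, at a cost $o(1)$, by its conditional expectation at the beginning of that window. Now $f_m(\xi_m)$ integrates out. Repeating this $m$ times gives the limit $\E_xF\cdot\prod_j\E f_j(\xi)$. Infinite words are truncated by means of \eqref{ideal}.

\smallskip
\noindent{\bf Step 2.} Different decoupled groups are independent. So the same asymptotic independence holds for products of functions $F$ over the groups, and hence, by approximation in $L^1$, for every bounded measurable function of all their ranked paths.

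The event that $X$ has a given record on $[0,h]$ is of this type: the decoupled groups do not touch, and each has the prescribed word. On this event the distance between the groups has a positive minimum. Thus $X'$ also coincides with its decoupled version, with probability tending to one.

This proves \eqref{lin} for one grid interval, even with an additional bounded measurable function of $Z(h)$ inside both expectations. The general case follows by induction on the number of intervals. Here we use the Markov property at time $h$, the tightness of $|V(h)|$ on the given record, and dominated convergence.

\smallskip
\noindent{\bf Step 3.} Apply \eqref{lin} with $f=[\log|\cdot|\,]_K$ and $|v|=1$. By Proposition \ref{matrix},
\[
\inf_{|v|=1}\E f(M_wv)\ge c_*N(w)-C_n-\E\Big(\log\sup_{|v|=1}|M_wv|-K\Big)^+ ,
\]
and the last term tends to zero as $K\to\infty$. Sum over a finite set of records whose total probability is close to one. On the complementary event, Proposition \ref{nomerge} bounds the integrand below by $-\min(K,C\nu)-H$. By Lemma \ref{cells}, the contribution of that event can be made arbitrarily small, uniformly in $K$. \ep

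\subsection{Systems with at least four particles}

In setting (S), let $t_j=jT$ and $\ell_j=1$. In setting (O), let $t_j=e^{jT}$ and $\ell_j=\sqrt{t_j}$, for $j\le0$.

In (O) we assume that $n\ge n_0$, where $n_0\ge4$ is given by Lemma \ref{rounds} for $\tau=c_*/2$. In (S), Assumption \ref{stab} forces every bond to fire. By ergodicity there is then $\tau>0$ such that all bonds fire during $[0,\tau]$ with $\pp_\pi$-probability at least $1/2$.

Let $X'$ be a solution from time $t_i$ on, with the same noise as $X$, and put
\[
u_j=\log^-\big(|D(t_j)|/\ell_j\big).
\]

\begin{prop}\label{tight}
There are $T$ and $J_0$ with the following property. Fix $J\le J_0$, and let $X$ be the stationary solution in (S), or the solution from the origin in (O). Then the variables $(u_J-u_i)^+$, over all $i<J$ and all choices of $X'$ with $u_i<\infty$, form a tight family. In (S), $J_0$ may be taken arbitrarily large.
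\end{prop}

\noindent{\bf Proof.} Rescale $[t_j,t_{j+1}]$ by $\ell_j$. It becomes an interval of fixed length, with drifts $\ell_j\delta$. Subdivide it in steps of length $\tau$, in time for (S) and in logarithmic time for (O). Then $\E_\pi N\ge\frac12\lfloor T/\tau\rfloor$. Put $\alpha=0$ in (S) and $\alpha=T/2$ in (O). For large $T$,
\[
\alpha-c_*\E_\pi N+C_n\le-5 .
\]
Fix such a $T$.

Let $\Delta_j=u_{j+1}-u_j$. By Proposition \ref{nomerge}, $\Delta_j\le\nu_j+H_j$. Here $\nu_j=C\nu+\alpha$ is computed from the rescaled gaps of $X$, and $H_j$ has a uniformly exponential conditional tail. Hence
\[
\Delta_j\le[\Delta_j]_K+(\nu_j-K/2)^++(H_j-K/2)^+ .
\]
By Lemma \ref{cells}, Proposition \ref{expand} and Fatou's lemma, we can fix $K$ so large that three things hold: $\int(\alpha-\psi_K)\,\dd\pi\le-4$; the second term has mean at most $1$ under $\pp_\pi$; and the third has conditional mean at most $1$.

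The lower limit defining $\psi_K$ is an increasing limit of infima. So there are $R>K$, an index $J_0$, and a bounded Borel function $\varphi$ with $\int\varphi\,\dd\pi\le-3$, such that for $j<J_0$
\[
\E\big[[\Delta_j]_K\,\big|\,\mathcal F_{t_j}\big]\le\varphi\big(Z(t_j)/\ell_j\big)\qquad\text{on }\{u_j\ge R\}.
\]
The restriction on $j$ serves only to make the drifts small in (O).

Put $\chi_j=\varphi(Z(t_j)/\ell_j)+(\nu_j-K/2)^++1$. Let $m_j$ be $[\Delta_j]_K+(H_j-K/2)^+$ minus its conditional mean. Then
\[
\Delta_j\le\chi_j+m_j+C\,\mathbf 1_{\{u_j<R\}} .
\]
As for a queue \cite{Lo}, summing from the last index at which $u_j<R$ gives
\begin{equation}\label{loynes}
u_J\le u_i+R+C+\max_{i\le l\le J}\ \sum_{j=l}^{J-1}(\chi_j+m_j).
\end{equation}

The martingale differences $m_j$ have uniformly bounded conditional exponential moments. Chernoff's bound and a union bound show that $\max_l\sum_{j=l}^{J-1}(m_j-\frac12)$ has an exponential tail, uniformly in $i$ and $X'$.

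In (S), the sequence $\chi_j$ is stationary and ergodic, with mean at most $-1$. So $\sup_{l\le J}\sum_{j=l}^{J-1}(\chi_j+\frac12)$ is almost surely finite. In (O), the same is true for the driftless system, and hence for the given one, whose law on $[0,1]$ is equivalent. \ep

\begin{cor*}\end{cor*}
\vspace{-2em}
\begin{lemma}\label{atoms}
In the situation of Proposition \ref{tight}, the conditional law $\mu$ of $\overline X(t_J)$ given $W$ has almost surely no atoms.
\end{lemma}

\noindent{\bf Proof.} Let $\mu_i$ be the conditional law given the increments of $W$ after $t_i$. By martingale convergence, $\mu_i\to\mu$ weakly as $i\to-\infty$, almost surely.

Take $X'(t_i)$ to be an independent copy of $X(t_i)$. Given these increments, $\overline X(t_J)$ and $\overline{X'}(t_J)$ are independent with law $\mu_i$. The law of $Z(t_i)/\ell_i$ tends to $\pi$ in total variation, and $\pi$ has a density. So the $u_i$ are tight, and by Proposition \ref{tight} so are the corresponding $u_J$. By Fatou's lemma,
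\[
\E\,(\mu\otimes\mu)\{|y-y'|<\eta\}\le\liminf_{i\to-\infty}\pp\big(|D(t_J)|<\eta\big).
\]
The right side tends to zero with $\eta$. \ep

\noindent{\bf Proof of Theorem \ref{T1}.} If (U) fails, apply Lemma \ref{U}. Otherwise decouple a maximal group of at least $n_0$ tied particles at time zero. Its block inherits Condition \ref{c1}, (U) and the bound $\Sigma$. Choose $t_J<t$ so small that, with positive probability, the group does not touch another particle before $t_J$.

The decoupled group and its noise are independent of the other Brownian motions. By Lemma \ref{atoms}, its centred position at $t_J$ therefore has an atomless conditional law given $W$. It cannot equal a function of $W$ with positive probability. So $X$ is not strong on $[0,t]$. Pathwise uniqueness fails by the Yamada--Watanabe theorem. \ep

\noindent{\bf Proof of Theorems \ref{T2} and \ref{T3} for $n\ge4$.} Theorem \ref{T2} follows from Lemma \ref{U} if (U) fails, and from Lemma \ref{atoms} in setting (S) if it holds, as it does under Condition \ref{c2}.

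By Proposition \ref{nomerge}, the lower truncation in Proposition \ref{expand} may be removed as $K\to\infty$. Thus
\[
\liminf_{x'\to x}\E\log\frac{|D(T)|}{|D(0)|}\ge c_*\E_xN-C_n .
\]
Convergence to equilibrium gives $\E_xN\ge cT$ for large $T$, which proves \eqref{lyap}.

For \eqref{nosync}, choose $i$ so large that the law of the gaps of $X$ after time $t_i$ is close in total variation to the stationary law. We have $u_i<\infty$ by Proposition \ref{nomerge}. Then \eqref{loynes} shows that $u_J$ is bounded with probability close to one, uniformly in $J>i$. Proposition \ref{nomerge} covers the times between consecutive $t_J$. \ep

\subsection{Systems with at most three particles}

\noindent{\bf Proof of Theorems \ref{T2} and \ref{T3} for $n\le3$.} We treat $n=3$. The case $n=2$ is the same, with a single bond and without the need for the event $G$.

\smallskip
\noindent{\bf Step 1.} Let $Z$ be stationary. Let $H^{(m)}$ be the variable of Lemma \ref{radial} for the process restarted at time $m$, and let $j(m)$ be the number of $T_j$ in $[0,m]$. For $t\in[m,m+1]$ with $t\le T_j$,
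\[
\log^-|X(t)|\le\log^-|X(m)|+(H^{(m)})^++b\,\big(j-j(m)+1\big).
\]
The process $|X|=Y_3-Y_1$ dominates a reflected Brownian motion with drift. So the first two terms on the right are integrable and stationary, and hence are $o(m)$. By ergodicity, $j(m)\ge cm$ for large $m$. Therefore the event $G$ of Lemma \ref{group}, with $r=1$ and $T=\infty$, has probability close to one for large $K$.

There is thus a compact set $\mathcal O$ in the open quadrant, of positive Lebesgue measure, on which $\pp_z(G)\ge3/4$. Since there are no triple collisions, $T_j\to\infty$. By Lemma \ref{group} and \eqref{ideal}, there is $\ve>0$ such that $|D(t)|\to0$ with probability at least $1/2$ whenever $Z(0)\in\mathcal O$ and $|D(0)|\le\ve$. We take $\ve$ less than half the distance from $\mathcal O$ to the boundary.

\smallskip
\noindent{\bf Step 2.} We steer an arbitrary pair into this set. Give $W_i$ the drift $\pm m$ for a time $s/m$, and let $m\to\infty$. In both systems the other particles freeze, and particle $i$ follows the equation $\dot y=\pm\sigma_{\text{rank of }y}$ for time $s$. The convergence is locally uniform in the initial points. By Girsanov's theorem, every neighbourhood of the result of finitely many such moves is reached with positive probability, locally uniformly.

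First move one particle far up and another far down, so that both systems have the same order. Moves that preserve this order do not change $D$. With the third particle far away, carry one member $i$ of bond $k$ across the other member $j$, in the direction in which its volatility decreases. This leaves the other coordinates of $D$ unchanged and multiplies $D_i-D_j$ by
\[
\min(\sigma_k,\sigma_{k+1})/\max(\sigma_k,\sigma_{k+1})<1 .
\]
Repeating such crossings brings $D_i$ and $D_j$ arbitrarily close to a fixed strict convex combination of their values. Alternating between the two bonds, we make $|D|<\ve$, with both gaps above $2\ve$. From there, the gaps enter $\mathcal O$ with positive probability without falling to $\ve$, and so without changing $D$.

Consequently, $\pp(|D(t)|\to0)$ is bounded below on compact sets of pairs of centred configurations with distinct coordinates. By the ergodic theorem for each of the two gap processes, the pair visits such a set at infinitely many integer times. L\'evy's zero--one law gives $|D(t)|\to0$ almost surely.

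\smallskip
\noindent{\bf Step 3.} In the notation of Lemma \ref{atoms}, with $t_J=0$, it follows that $\E(\mu_i\otimes\mu_i)\{|y-y'|>\eta\}\to0$ for every $\eta>0$. So $\mu$ is a point mass, and the stationary solution is strong. \ep

\end{document}
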